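\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Motion by mean curvature at fixed temperature]{Motion by mean curvature for some stochastic phase field equations at fixed temperature}
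\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic scaling limit of a nonlocal bistable equation forced by a noise of fixed strength and fixed correlation length. The interaction is ferromagnetic, invariant under rotations, and decays faster than any exponential. In every dimension $d\geq2$, at every sufficiently low temperature, and for almost every interaction in an infinite-dimensional family, we prove that a well prepared interface moves by mean curvature for as long as this flow is smooth. The coefficient is the ratio of the surface tension to a Green--Kubo friction, and both are positive and finite. In particular, convex droplets obey the Lifshitz law with a sharp constant.
\end{abstract}
\maketitle

\section{Introduction}

We are interested in the behavior, as $N\to\infty$, of the field $u(Nx,N^2t)$, where $u$ solves, on the torus of side $N$, an equation of the type
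\be\label{model}
du=\big(K*\tanh(\beta u)-u\big)\,dt+\sqrt{2/\beta}\;J*dW .
\ee
Here $W$ is a cylindrical Wiener process, $J$ is a smooth radial probability density with compact support, and $K=J*J$. The equation is reversible (see \cite{KT} for its gradient structure), and for large $\beta$ it has two pure phases. Neither $\beta$ nor $J$ depends on $N$. The phases therefore contain a positive density of droplets, and the interface between them fluctuates and has overhangs.
\smallskip

We add to the interaction an arbitrarily small ferromagnetic many-body term, with coefficients $\lambda\in[0,1]^\N$. Our result, Theorem~\ref{main}, is that for almost every $\lambda$ the interface moves in the limit with normal velocity
\be\label{mcf}
v=\frac\sigma\zeta\,\mathcal H .
\ee
In this formula $\mathcal H$ is the sum of the principal curvatures, $\sigma$ is the surface tension of the Gibbs measure, and $\zeta$ is a friction coefficient defined by the equilibrium dynamics of a flat interface.
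\smallskip

The initial laws must be well prepared, and the flow \eqref{mcf} must be smooth. The restriction to almost every $\lambda$ is used at a single point, to exclude the coexistence of two different equilibrium structures of a flat interface. For a prescribed $\lambda$, such as the value $\lambda=0$ which gives exactly \eqref{model}, we obtain the theorem only under the hypothesis that all these structures have the same friction.
\smallskip

The proof follows the field $\omega=\nabla\log f_t$, where $f_t$ is the density of the law with respect to the Gibbs measure. Seen from a point of the interface, $N\omega$ converges to an invariant vector of the linearized semigroup. This semigroup is a symmetric contraction and, by the comparison principle, it preserves positivity. A Perron--Frobenius argument then shows that the invariant vector is unique up to a factor, which is the normal velocity. No spectral gap for the interface is needed.
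\smallskip

The velocity is found from a balance of momentum. This rests on a bounded vector field which preserves the Gibbs measure and translates interfaces. The difficulty is that the stress in the two phases must be known up to $o(1/N)$, so that the droplets must relax fast enough. We prove this with the same vector field, which we use to drag a droplet out of any given region. The limiting equations are finally compared with the smooth flow through a relative energy.
\bigskip

The law \eqref{mcf} was predicted by Lifshitz \cite{Li} and by Allen and Cahn \cite{AC}. Spohn \cite{Sp} formulated it as a scaling limit for short range reversible dynamics at fixed temperature. Funaki and Spohn \cite{FS} proved it for an effective model, in which the interface is a graph with convex energy, the bulk is absent, and the mobility is constant by construction. Cardaliaguet, Dirr and Souganidis \cite{CDS}, whose paper is our starting point, treated a continuous version of that model with a smooth noise of fixed strength. Armstrong and Dario \cite{AD} obtained a rate for the lattice model.
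\smallskip

For systems with two phases, the derivations that we know of remove the thermal fluctuations through a second limit. The range of the interaction diverges in De Masi, Orlandi, Presutti and Triolo \cite{DOPT} and in Katsoulakis and Souganidis \cite{KS}. The stirring becomes infinitely fast in Glauber--Kawasaki dynamics (see Funaki \cite{Fu2} and its references), and the noise vanishes on the scale of the interface in \cite{Fu1}. Lacoin, Simenhaus and Toninelli \cite{LST} work in the plane at zero temperature. At fixed positive temperature, a polynomial bound on the mixing time of the planar Ising model with plus boundary conditions was obtained only recently, by Ganguly and Gheissari \cite{GG}.
\smallskip

We use many known ideas. The linearized semigroup is that of Helffer and Sj\"ostrand \cite{HS}, and our uniqueness statement for it plays the role of Varadhan's theorem on closed forms \cite{Va}. The surgery of contours follows the $L^1$ theory of the Wulff construction \cite{BIV}. The relation between stress and surface tension is due to Kirkwood and Buff \cite{KB}. Generic uniqueness through differentiability is classical for bulk phases \cite{Is}. The passage to the limit in the dissipation is in the spirit of \cite{SS}, and the last step is the weak-strong uniqueness argument of \cite{FHLS,HL}.

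\subsection*{Organization of the paper}
Section~\ref{s2} contains the assumptions, the result and the contour representation. The droplets are studied in section~\ref{s3}, the surface tension in section~\ref{s4} and the friction in section~\ref{s5}. The theorem is proved in section~\ref{s6}. The Appendix contains the Peierls estimate and a consequence of the ratio ergodic theorem.

\subsection*{Notation}
We set $\T_N=(\R/N\Z)^d$ and write $\tau_x$ for the shift. The letter $c$, as an index, stands for a unit lattice cube, identified with its center. Distances are measured in $\ell^\infty$, cubes are adjacent if they touch, and $\Lambda_r$ is the union of the cubes with $|c|\le r$. The $L^2(dx)$ product is $\la\cdot,\cdot\ra$. Derivatives in space are written $D$, $\partial_i$ and $\div$, while $\nabla$ is the $L^2$ gradient with respect to the field. Unless we say otherwise, constants may depend on $d$, $J$ and $\beta$.

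\subsection*{Terminology}
A vector field is a map $\phi\mapsto Z(\phi,\cdot)\in L^2_{loc}$. It is closed if, for every box and almost every value of $\phi$ outside the box, its restriction to the box is a weak gradient. It is equivariant if $Z(\phi,x)=Z(\tau_x\phi,0)$.

\section{The equation and its Gibbs measure}\label{s2}

The theorem is stated in subsection~\ref{s21}. Subsection~\ref{s22} recalls some standard facts, and subsection~\ref{s23} introduces the contours.

\subsection{The assumptions and the result}\label{s21}
Let $d\ge2$. We assume that
\be\label{J}
J\ge0\ \text{ is smooth, radial, supported in $\{|x|\le1/8\}$, and }\textstyle\int J=1 .
\ee
To a distribution $\phi$ we associate $u=j*\phi$, where $j=\beta^{-1/2}J$, and $q=\tanh(\beta u)$.

The many-body terms are built from kernels $\kappa_k\geq0$, $k\in\N$, each with an even number $n_k$ of arguments in $\R^d$. We assume that
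\be\label{kappa}
\begin{cases}
\text{$\kappa_k$ is smooth, symmetric and invariant under all isometries of $\R^d$,}\\
\text{it vanishes when two of its arguments are more than $k$ apart,}\\
\text{and } 4^{n_k}\int\kappa_k(0,x_2,\dots,x_{n_k})\,dx\le2^{-k}.
\end{cases}
\ee
We also assume that the family is total. By this we mean that, for every even $n$ and every $r$, the $\kappa_k$ with $n$ arguments and range at most $r$ span an $L^1(dx_2\cdots dx_n)$-dense subspace of the symmetric invariant kernels of that range. Such families exist by separability. Set
\[
P_k=\int\kappa_k(x_1,\dots,x_{n_k})\Big[\prod_i(1+q(x_i))+\prod_i(1-q(x_i))\Big]dx ,
\]
and let $P_{k,c}\in[0,1]$ be the part of this integral where $x_1\in c$. For $\lambda\in[0,1]^\N$, let
\be\label{Psi}
\Psi(\phi)=\int_{\T_N}\log(2\cosh\beta u)\,dx+\sum_k\lambda_k\ep_kP_k .
\ee

The numbers $\ep_k>0$ are fixed, and any sufficiently small choice will do. We require $\ep_k\le\exp(-\beta(2k+5)^{d+2})$. Moreover, constants $C_k$ which depend only on $d$, $J$, $\beta$, $k$ and $\kappa_k$ appear below, and we require $C_k\ep_k^{1/3}\le e^{-k^2}$. Sums over $k$ then converge faster than exponentially, which we use without further comment.

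The equation is
\be\label{eq}
d\phi=(\nabla\Psi(\phi)-\phi)\,dt+\sqrt2\,dW\quad\text{in }\T_N .
\ee
For $\lambda=0$, the field $u$ solves \eqref{model}. The reversible measure is $\mu=\mu_N\propto e^{\Psi}\mathcal N$, where $\mathcal N$ is the law of white noise. We write $H(\nu)$ for the entropy of $\nu$ relative to $\mu$.

\begin{thm}\label{main}
Assume \eqref{J}, \eqref{kappa} and that the family $(\kappa_k)$ is total. Let $\beta\ge\beta_0(d,J)$, and let $(\ep_k)$ be as above. For almost every $\lambda$, with respect to the product of Lebesgue measures, there exist $m_*,\sigma,\zeta\in(0,\infty)$ with the following property.

Let $(E_t)_{t\in[0,T]}$ be a smooth family of open subsets of $\T_1$ whose boundaries move with inner normal velocity \eqref{mcf}. Let $\nu_t$ be the law at time $t$ of a solution of \eqref{eq}. Suppose that the two relations
\be\label{concl}
\begin{cases}
q(N\cdot,N^2t)\to m_*(2\one_{E_t}-1)\quad\text{weakly in $L^2(\T_1)$, in probability,}\\[1mm]
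N^{1-d}H(\nu_{N^2t})\to\sigma\Per(E_t),
\end{cases}
\ee
hold at $t=0$ as $N\to\infty$. Then they hold at every $t\in[0,T]$.
\end{thm}

Admissible initial laws exist. By Proposition~\ref{ldp}, it suffices to condition $\mu$ on a slowly shrinking neighborhood of the initial profile.

A smooth strictly convex $E_0$ shrinks to a point at a finite time $T_*$ \cite{GH,Hu}. In that case the proof gives \eqref{concl} for all $t\ge0$, with $E_t=\emptyset$ for $t\ge T_*$. Thus a ball of radius $rN$ disappears, on the macroscopic scale, at time $\zeta r^2N^2/(2(d-1)\sigma)$.

Until Proposition~\ref{generic}, $\lambda$ is arbitrary.

\subsection{Basic properties}\label{s22}
Write $\nabla\Psi=j*p$ with $p=\delta\Psi/\delta u$. Then $p=\beta(q+(1-q^2)r)$, where $r=\sum\lambda_k\ep_k\,\delta P_k/\delta q$ is nondecreasing in $q$ and $|r|\le1/4$. Hence $p$ is nondecreasing in $q$, $|p|\le\beta$, and the equation for $u$ has a comparison principle. The Hessian $\mathcal A=\nabla^2\Psi$ has a bounded smooth kernel, which is nonnegative, and positive near the diagonal.

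Since $p$ is bounded and Lipschitz, \eqref{eq} can be solved pathwise, also in $\R^d$ or with $\phi$ frozen outside a box. Gronwall's lemma gives a finite speed of propagation: up to a fixed time, the data and the noise outside $\Lambda_{2R}$ change the solution in $\Lambda_R$ by at most $Ce^{-R}$. The same holds for the linearized flow $\mathcal K_t$, defined by $\partial_t\mathcal K_t=(\mathcal A(\phi_t)-1)\mathcal K_t$ and $\mathcal K_0=1$.

Let $X_c$ be the norm of $\phi$ in the dual of $H^d(c)$. Consider a measure proportional to $e^U\mathcal N$ with $|\nabla U|\le C$ pointwise. Its stationary Langevin equation represents $\phi$ as a white noise plus a bounded function, so that
\be\label{tame}
\E\exp\Big(t\sum_{c\in S}X_c\Big)\le e^{C(1+t^2)|S|}.
\ee
Such a measure satisfies a Poincar\'e inequality whose constant depends only on $C$ and on the volume \cite{AS}.

The next identities are classical in finite dimension \cite{BGL,HS} and extend by Galerkin approximation. Let
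\[
f_t=d\nu_t/d\mu,\quad\omega=\nabla\log f_t,\quad I=\E_{\nu_t}\|\omega\|^2,\quad\Div Z=\tr\nabla Z+\la\nabla\Psi-\phi,Z\ra .
\]
Then
\be\label{ent}
H(\nu_t)+\int_0^tI\le H(\nu_0),\qquad\frac d{dt}\E G=-\E\la\omega,\nabla G\ra,\qquad\E\la\omega,Z\ra=-\E\Div Z .
\ee
Let $\mathsf P_t=e^{t\mathsf L}$ be the transition semigroup, and set $T_tZ(\phi)=\E_\phi[\mathcal K_t^*Z(\phi_t)]$. Then $\nabla\mathsf P_t=T_t\nabla$ and $T_t=e^{-t\mathcal L}$, where $\mathcal L=-\mathsf L+1-\mathcal A$ is symmetric and
\[
\E_\mu\la Z,\mathcal LZ\ra=\E_\mu(\Div Z)^2+\tfrac12\E_\mu\|\nabla Z-(\nabla Z)^*\|_{HS}^2\ge0 .
\]
So $T_t$ is a self-adjoint contraction, on the torus and in a box with frozen exterior. In particular,
\be\label{transport}
\E_{\nu_{t+1}}\la\omega,Z\ra=\E_{\nu_t}\la\omega,T_1Z\ra .
\ee
Finally, if $\mathcal D$ is a skew-adjoint differential operator, then $\tr(\mathcal D\nabla^2U)=0$, and hence
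\be\label{skew}
\Div(\mathcal D\nabla U)=\la\mathcal D\phi-\mathcal D\nabla\Psi,\nabla U\ra,\qquad\Div(\mathcal D\nabla\Psi)=\la\mathcal D\phi,\nabla\Psi\ra .
\ee

\subsection{The contours}\label{s23}
Given $\phi$, we draw independent auxiliary variables, which we call marks. Each cube receives a mark $+1$, $-1$ or $0$, with probabilities
\[
\pi_c^\pm=(1-e^{-\beta})\exp\int_c\log\frac{1\pm q}2,\qquad\pi_c^0=1-\pi_c^+-\pi_c^- .
\]
By Jensen's inequality, $\pi_c^0\geq e^{-\beta}$. Each pair $(c,k)$ is marked as active with probability $1-\exp(-\lambda_k\ep_k(1+P_{k,c}))$. Its support is $c+\Lambda_{k+2}$ and its size is $(2k+5)^{d+1}$. We write $\iota$ for a mark of either kind and $\pi_\iota$ for the probability of its value. Every law of $\phi$ is extended to the marks in this way.

The joint density of $\mu$ is a product of factors with bounded logarithmic gradients. The factor of a cube marked $\pm1$ is a constant times $\exp(\pm\beta\int_cu)$, and that of an inactive pair is $1$.

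A cube is good if it carries the same nonzero mark as all its neighbors and lies in no active support. Otherwise it is bad. A contour $\gamma$ is a connected component of bad cubes, with the marks on it and next to it, up to a change of sign. Its size $\|\gamma\|$ is its number of cubes plus the sizes of its active pairs. When its diameter is less than $N/10$, its hull $V(\gamma)$ is the union of $\gamma$ and its holes. Such a contour can be erased, by giving it the exterior sign and flipping the marks and $\phi$ in the holes of the opposite sign.

Given the marks, $\phi$ is an independent white noise with mean $\pm\sqrt\beta$ on each good cube. The integral over $\phi$ therefore factorizes. We denote by $w(\gamma)$ the factor of a contour, divided by that of the same number of good cubes.

\begin{lem}\label{peierls}
There is $c_0=c_0(d,J)>0$ such that, for large $\beta$, $w(\gamma)\le e^{-\alpha\|\gamma\|}$ with $\alpha=c_0\beta$.
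\end{lem}

The proof is in the Appendix. Fix $C_1=C_1(d)$ such that at most $e^{(C_1-5)n}$ contours of size $n$ contain a given cube in their hull. We take $\beta$ so large that $\alpha\ge1000\,d\,C_1$, and we set
\[
L=\frac{\log N}{10\,C_1}.
\]
A contour is small if $\|\gamma\|\le L$. We denote by $B$ the configuration of marks left after erasing the small contours, and also its set of bad cubes. We write $\hat B$ for $B$ together with the field on its cubes, and $\chi=(1+m)/2$, where $m$ is the mark in $B$.

Given $\hat B$, the small contours form a gas with weights $w$, in which no two contours touch and none touches $B$. It is dominated by independent contours and has a convergent cluster expansion \cite{KP}. Also $\mu(B)\le\prod_{\gamma\in B}w(\gamma)$. Hence $\E_\mu e^{\|B\|}\le C$ and, by the entropy inequality,
\be\label{size}
\E_\nu\|B\|\le H(\nu)+C .
\ee
All this holds for any threshold between $L$ and $N/10$. The description of the gas also holds in a box with a boundary condition, if $B$ stands for the contours which meet the complement and all the others are called small.

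The gas in $\R^d$ defines the pure phases $\mu^\pm$. The measure $\mu^+$ is the limit of the Gibbs measures with $q=1$ outside a large box. By monotonicity it is the maximal Gibbs measure, so it is invariant under isometries and under the dynamics. We set $m_*=\mu^+(q(0))>0$. If $|Y|\le1$ depends on $\Lambda_r$, the cluster expansion gives
\be\label{mix}
\big|\mu(Y|\hat B)-\chi(0)\mu^+(Y)-(1-\chi(0))\mu^-(Y)\big|\le Cr^d\big(e^{-2\dist(\Lambda_r,B)}+N^{-10d}\big).
\ee

Given $\hat B$, the measure $\mu$ is reversible for the following process, taken from \cite{FFG}. An admissible small contour is born, with its field, at rate $w(\gamma)$. It dies at rate one and is replaced by fresh white noise. The field of each good cube is refreshed at rate one, a move which we count as a contour of size and weight one. Let $\mathsf G$ be the generator.

\begin{lem}\label{poisson}
If $|Y|\le1$ depends on a set $S$ of cubes, then $Y-\mu(Y|\hat B)=-\mathsf GU$, where the move associated with $\gamma$ changes $U$ by at most $C\sum_{c\in V(\gamma)}e^{-\dist(c,S)}$.
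\end{lem}

\begin{proof}
Call the last sum $h(\gamma)$. Run two copies, which differ by one move, with the same clocks. A contour present in only one copy dies at rate one, and it creates a new discrepancy $\gamma'$ at rate at most $w(\gamma')$ if $\gamma'$ touches it. By Lemma~\ref{peierls}, the sum of $w(\gamma')h(\gamma')$ over such $\gamma'$ is at most $h(\gamma)/2$. So the expected sum of $h$ over the discrepancies decays like $e^{-t/2}$. Discrepancies in the field of a good cube disappear at rate one and do not spread. It remains to integrate the semigroup in time.
\end{proof}

Apply the lemma to $F=\int\psi(x/N)q\,dx$, with $\psi$ continuous. Each move changes $F$ and $U$ by at most $CL^d$, and the total rate is at most $CN^d$. As in \cite{Ch}, the Laplace transform $\ell$ of $F-\mu(F|\hat B)$ then satisfies $|\ell'(t)|\le C|t|N^dL^{2d}\ell(t)$. With \eqref{mix} and the bound on $\E_\mu e^{\|B\|}$, we obtain, for all $\ep>0$,
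\be\label{conc}
N^{1-d}\log\mu\Big(\Big|\int\psi(x/N)\big(q-m_*(2\chi-1)\big)dx\Big|>\ep N^d\Big)\to-\infty .
\ee

\section{The droplets}\label{s3}

We show here that, when $I$ is small, the small contours are in equilibrium given $\hat B$. Subsection~\ref{s31} contains a Poincar\'e inequality and subsection~\ref{s32} the resulting replacement estimate. In subsection~\ref{s33} we apply it to the stress.

\subsection{A Poincar\'e inequality}\label{s31}
Let $V$ be the hull of a contour of size $n$, and let $\partial V$ be the set of its cubes adjacent to $V^c$. Let $\mathcal C_V$ be the event that $\partial V$ and its exterior neighbors are marked $+1$ and that no active support meets both $V$ and $V^c$. Given $\mathcal C_V$ and everything outside $V$, the field in $V$ has a fixed law $\mu_V$.

\begin{lem}\label{gap}
For all $F$, we have $\Var_{\mu_V}F\le Ce^{4n}\,\mu_V(\|\nabla F\|^2)$.
\end{lem}

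What matters is that the exponent does not grow with $\beta$, so that the Peierls weight dominates it.

\begin{proof}
Let $O=V\setminus\partial V$. Let $\bar\mu$ be the Gibbs measure obtained by setting $q=1$, and replacing $\log(2\cosh\beta u)$ by $\beta u$, outside $O$. On $V$, the logarithm of $d\mu_V/d\bar\mu$ involves only many-body terms which cross $\partial V$, and its oscillation is at most $n$. It thus suffices to show that the spectral gap of $\bar\mu$ is at least $e^{-2n}/(Cn^C)$.

The measure $\bar\mu$ is the product of the law of $u|_O$ and of a Gaussian measure, so we only need to consider functions of $u|_O$. In this proof $u$ and $\mathsf P_t$ refer to the dynamics of $\bar\mu$. We put $\eta=\exp(-C_2n^d)$, where $C_2$ will be chosen large.
\smallskip

\emph{Step 1: a moving subsolution.} We work on an auxiliary torus of even side $R$, to be chosen polynomial in $n$. Let $h_0$ be smooth, with $|h_0|\le M$, equal to $-M$ on a neighborhood of $V$, and such that $h_0(\cdot+Re_2/2)=-h_0$. We take it supported in two cubes of side $Cn$, and nonpositive in the one which contains $V$. Let
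\[
h_t=h_0(\cdot-ste_1)-R^{-d},
\]
and let $\mu^t$ be proportional to $e^{\la h_t,u\ra}\mu_R$. Start from $\mu^0$ the process
\[
d\varphi=\big(j*(p+h_t)-\varphi-s\,\partial_1j*(p+h_t)\big)dt+\sqrt2\,dW ,
\]
and put $v=j*\varphi$. By \eqref{skew}, the divergence of the last drift with respect to $\mu^t$ is $s\la v,\partial_1h_t\ra=-\partial_t\log\mu^t$. Therefore $\varphi_t$ has law $\mu^t$.

That drift is bounded by $Cs(1+M)$. We choose $s=R^{-d}/(C'M)$, so that on $O$ it is dominated by the negative field. By the comparison principle, if $u$ is driven by the same noise and $u\ge v$ on $O$ at time $0$, this remains true at all times. We stop at the time $T=R/(2s)$, when both cubes are at distance at least $R/4$ from $V$.

Under $\mu^0$, the field $v$ is, on $O$, at most $1-M/\beta$ plus a centered Gaussian field. We can thus take $M$ polynomial in $n$ so that the following holds. Whenever the initial law of $u|_O$ has a density of norm at most $\eta^{-1}$ in $L^4(\bar\mu)$, the initial ordering fails with probability at most $\eta$.
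\smallskip

\emph{Step 2: the final law.} Consider first the measure $\mu'$ defined like $\mu^T$ but without the constant $-R^{-d}$. Its density with respect to $\mu_R$ has $L^2$ norm at most $\exp(CM^2n^d)$. Use the contour representation with threshold $R/10$, and let $R$ be a large enough polynomial in $n$. By Lemma~\ref{peierls} and the Cauchy--Schwarz inequality, with $\mu'$-probability at least $1/2$ all contours are small, and those whose hulls come near the two cubes have total size less than $R/10$.

The symmetry of $h_0$ makes the exterior sign equal to $+1$ on half of this event. Given the contours just mentioned, the others do not feel the field $h_T$. With conditional probability at least $e^{-n}$, none of their hulls meets $\partial V$. Hence $\mu'(\mathcal C_V)\ge e^{-n}/4$.

The constant $-R^{-d}$ multiplies the density by a factor which is bounded below outside a set of probability $e^{-R^d/C}\le\eta$. We conclude that the law $\vartheta$ of $v_T|_O$ satisfies
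\be\label{doeblin}
\vartheta\ge a\bar\mu-\vartheta',\qquad a=e^{-2n}/C,\qquad0\le\vartheta'\le a\bar\mu,\qquad|\vartheta'|\le\eta .
\ee
Near $V$, both $\mu^T$ and $\bar\mu$ are mixtures of perturbations of $\mathcal N$ with bounded gradient. So $\|d\vartheta/d\bar\mu\|_4\le e^{Cn^d}$, with $C$ independent of $C_2$.
\smallskip

\emph{Step 3: the gap.} Bounded increasing functions span a dense subspace of $L^2(\bar\mu)$. Let $F$ be one of them, with mean zero, and let $g$ be the bottom of its spectral measure. We may assume that $g\le1$. The functions $f=\mathsf P_rF/\|\mathsf P_rF\|_2$ are increasing, and $\|\mathsf P_tf-e^{-gt}f\|_2\to0$ as $r\to\infty$, for each $t$.

Girsanov's formula and Nelson's hypercontractivity give $\|\mathsf P_{10}\|_{L^2\to L^4}\le e^{Cn^d}$. By interpolation, $\|f\|_1\ge\|\mathsf P_{10}f\|_1\ge e^{-Cn^d}$. Let $M_1=e^{C''n^d}$, with $C''$ large and independent of $C_2$, and set
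\[
\varkappa=\sup\big\{-\bar\mu(\rho f):\ \rho\ge0,\ \bar\mu(\rho)=1,\ \|\rho\|_4\le M_1\big\}.
\]
The choice of $\rho$ proportional to $\one_{f<0}$ shows that $\varkappa\ge M_1^{-1}$.

Start $u$ from an admissible $\rho$. By Step 1 and H\"older's inequality,
\[
\E f(u_T)\ge\vartheta(f)-CM_1\eta^{1/3}.
\]
The measure $\vartheta-a\bar\mu+\vartheta'$ is nonnegative and, once normalized, it is admissible. So \eqref{doeblin} gives $\vartheta(f)\ge-(1-a+\eta)\varkappa-\eta^{1/2}$. Taking the supremum over $\rho$, we find
\[
e^{-gT}\varkappa\le(1-a+\eta)\varkappa+CM_1\eta^{1/3}+o(1).
\]
For large $C_2$ this yields $e^{-gT}\le1-a/2$, and hence $g\ge a/(2T)$.
\end{proof}

\subsection{The replacement estimate}\label{s32}
Let $\nu=f\mu$ and $I=\E_\nu\|\nabla\log f\|^2$.

\begin{lem}\label{repl}
Let $Y_c$ depend on $\hat B$ and on the configuration in $c+\Lambda_r$, with $|Y_c|\le a_c(\hat B)\le1$. Then
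\be\label{rep1}
\Big|\E_\nu\sum_c\big(Y_c-\mu(Y_c|\hat B)\big)\Big|\le Cr^d\Big[\Big(I\,\E_\nu\sum_ca_c^2\Big)^{1/2}+N^{1/10}I\Big].
\ee
If $t_c$ is the total size of the small contours which meet $c+\Lambda_r$, or the largest size of a small contour whose hull meets this set, then
\be\label{rep2}
\E_\nu\sum_ca_c\one_{t_c\ge t}\le C_r\Big[e^{-\alpha t/2}\,\E_\nu\sum_ca_c+N^{1/10}I\Big].
\ee
In a box with any boundary condition, and for any function $F(\phi)$,
\be\label{rep3}
\Big|\E_\mu F\sum_c\big(Y_c-\mu(Y_c|\hat B)\big)\Big|\le Cr^d\Big(\E_\mu\|\nabla F\|^2\;\E_\mu\sum_ca_c^2\Big)^{1/2}.
\ee
\end{lem}

\begin{proof}
Let $M_\gamma$ be the stationary flow of the move which creates $\gamma$. It is a measure on pairs of configurations, whose marginals are at most $w(\gamma)\mu$ and $\mu$. We use a prime for the second configuration. The two agree outside $V=V(\gamma)$, and both lie in $\mathcal C_V$ or both lie in its flip. Lemma~\ref{gap} therefore gives
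\[
\mathcal E_\gamma:=\int(\sqrt f-\sqrt{f'})^2dM_\gamma\le Ce^{4\|\gamma\|}\,\E_\nu\|\omega\|^2_{L^2(V)} .
\]
By the choice of $C_1$ and $L$,
\be\label{sumE}
\sum_\gamma e^{-C_1\|\gamma\|}\mathcal E_\gamma\le CI,\qquad\sum_{\|\gamma\|\le L}\mathcal E_\gamma\le CN^{1/10}I .
\ee

By Lemma~\ref{poisson} and reversibility, the left side of \eqref{rep1} is at most
\[
\sum_\gamma\int h_\gamma|f-f'|\,dM_\gamma,\qquad h_\gamma=C\sum_ca_c\sum_{c'\in V(\gamma)}e^{-\dist(c',c+\Lambda_r)} .
\]
We use $|f-f'|\le(\sqrt f-\sqrt{f'})^2+2\sqrt f\,|\sqrt f-\sqrt{f'}|$. The first term contributes at most $Cr^dN^{1/10}I$, since the definition of $C_1$ leaves room in \eqref{sumE} for the factor $|V(\gamma)|$. By the Cauchy--Schwarz inequality, the second contributes at most
\[
C\Big(I\sum_\gamma e^{C_1\|\gamma\|}w(\gamma)\,\E_\nu h_\gamma^2\Big)^{1/2},
\]
and Lemma~\ref{peierls} gives \eqref{rep1}. For \eqref{rep3}, apply the Cauchy--Schwarz inequality directly to $\int h_\gamma|F-F'|\,dM_\gamma$.

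Finally, $f'\le2f+2(\sqrt f-\sqrt{f'})^2$. The probability that $\gamma$ is present, and that the configuration without it lies in an event $G$, is thus at most $2w(\gamma)\nu(G)+2\mathcal E_\gamma$. At most $|\Lambda_r|$ contours meet $c+\Lambda_r$. Removing them one at a time gives \eqref{rep2}.
\end{proof}

\subsection{The stress}\label{s33}
For a smooth $Y:\R^d\to\R^d$, consider the bounded vector field
\[
Z_Y=j*(Y\cdot Dp).
\]
For $Y=e_i$ it is $b_i=\partial_i\nabla\Psi$, the field used in the proof of Lemma~\ref{gap}.

Let $\mathcal D=Y\cdot D+\frac12\div Y$. Then $Z_Y=\mathcal D\nabla\Psi+R_Y$, where
\[
R_Y(y)=\int\Big[(Y(x)-Y(y))\cdot Dj(y-x)-\big(\div Y(x)+\tfrac12\div Y(y)\big)j(y-x)\Big]p(x)\,dx .
\]
By \eqref{skew}, $\Div Z_Y=-\la\phi,Z_Y\ra+\tr\nabla R_Y+\la\nabla\Psi,R_Y\ra$. An integration by parts in space gives
\[
-\la\phi,Z_Y\ra=\int\div Y\,\big(up-\log(2\cosh\beta u)\big)dx-\sum_k\lambda_k\ep_kP_k^Y,
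\]
where $P_k^Y$ is defined like $P_k$, with the kernel $\sum_i\div_{x_i}(Y(x_i)\kappa_k)$. The function $up-\log(2\cosh\beta u)$ is bounded, and $\kappa_k$ is invariant under translations. It follows that
\be\label{stress}
\Div Z_Y=\sum_c\Theta_c(Y).
\ee
Here $\Theta_c(Y)$ is even in $\phi$, linear in $Y$, local up to the many-body tails, and bounded by a constant times the size of $DY$ near $c$. For a matrix $M$, we write $\mathsf T(M)$ for $\Theta_0(Y)$ with $Y(x)=Mx$.

The next lemma says that the part of $Z_Y$ which lies away from $B$ carries little momentum.

\begin{lem}\label{far}
Let $Y=Y(B,x)$ satisfy $|Y|+|DY|\le C$ and vanish within distance $5$ of $B$. Set
\[
\mathsf e(Y)=\sum_c\Big(\sup_c|DY|^2+e^{-\dist(c,B)}\sup_c|Y|^2\Big).
\]
Then
\[
|\E_\nu\la\omega,Z_Y\ra|\le C\big(I\,\E_\nu\mathsf e(Y)\big)^{1/2}+CN^{1/10}I+CN^{-d}.
\]
In a box, with distances measured to the union of $B$ and the complement,
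\[
|\E_\mu\la\nabla F,Z_Y\ra|\le C\big(\E_\mu\|\nabla F\|^2\,\E_\mu\mathsf e(Y)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
We integrate by parts for each value of the marks. This gives $\E_\nu\la\omega,Z_Y\ra=-\E_\nu\Xi$, where
\[
\Xi=\sum_c\Theta_c(Y)+\sum_\iota\la Z_Y,\nabla\log\pi_\iota\ra .
\]
Since $Z_Y$ vanishes on $B$, the same computation shows that $\mu(\Xi|\hat B)=0$. So $\Xi$ has mean zero under $\tilde\nu=\int\mu(\cdot|\hat B)\,d\nu$, and we compare its means under $\nu$ and $\tilde\nu$.

The terms $\Theta_c(Y)$ are handled by \eqref{rep1}. Cube marks within distance $3$ of $B$ contribute nothing. Consider a pair whose support touches $B$. If it is active, $Z_Y$ vanishes where $\nabla\log\pi_\iota$ does not. So, whatever its value, its term equals $-\lambda_k\ep_k\la Z_Y,\nabla P_{k,c}\ra$. These terms are also handled by \eqref{rep1}, and they account for the second part of $\mathsf e(Y)$.

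There remain the marks $\iota$ away from $B$. Condition on $\phi$ and on the other marks. If no value of $\iota$ creates a contour of size larger than $L$, then $\hat B$ does not depend on $\iota$, and the term has conditional mean zero under both measures. Otherwise, the small contours next to $\iota$ have total size at least $L/2$, or $\iota$ is a pair of size at least $L/4$. If $\iota$ is a pair, it is then inactive, so that its term is $O(C_k\ep_k)$. By \eqref{rep2} and the decay of $\ep_k$, these cases contribute at most $CN^{1/10}I+CN^{-d}$.

In a box there is no threshold, and we use \eqref{rep3}.
\end{proof}

\section{The surface tension and the interface states}\label{s4}

The surface tension is constructed in subsection~\ref{s41}. In subsection~\ref{s42} we introduce the measures which describe the field seen from a point of the interface. Their structure is determined in subsection~\ref{s43}.

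\subsection{The surface tension}\label{s41}
We allow the marks to be drawn on a lattice $A\Z^d$, with $A$ close to an orthogonal matrix. The estimates of subsection~\ref{s23} are uniform in $A$. In the coordinates of the lattice, $A$ is a parameter of the interaction, like the $\lambda_k$.

We have $\mu(B)=\mu(\emptyset)W(B)$, where $\emptyset$ is the constant configuration $+1$ and
\[
W(B)=e^{-\Phi(B)}\prod_{\gamma\in B}w(\gamma).
\]
Here $\Phi(B)$ is the sum of the terms of the cluster expansion which touch $B$, and $|\Phi(B)|\le|B|$.

The pattern $B|_\Delta$ in a set $\Delta$ of cubes records the marks, the bad cubes and the active pairs which meet $\Delta$. Its weight is defined by the same formula, omitting the factors which involve cubes outside $\Delta$ and computing $\Phi$ in $\Z^d$.

A cell is the set of lattice cubes whose centers lie in a cube of side $\ell$ and of arbitrary orientation. Given a reference sign function, the defect $\mathsf d$ of $B$ along the boundary of a cell $\Delta$ is the sum of
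\begin{itemize}
\item $\sum_{c\in B}e^{-\dist(c,\partial\Delta)}$,
\item the total size of the active pairs which cross $\partial\Delta$,
\item the number of cubes along $\partial\Delta$ whose mark differs from the reference.
\end{itemize}
The defect of a pattern is defined in the same way. We use three operations.
\smallskip

\emph{Cutting.} By \eqref{tame}, changing $k$ cube factors changes a weight by a factor of at most $e^{Ck}$. With the decay of the cluster terms, this gives
\[
W(B)\le2e^{C\mathsf d}\,W(B|_\Delta)W(B|_{\Delta^c}).
\]

\emph{Pasting.} Take patterns in $\Delta$ and in $\Delta^c$ with defects at most $\mathsf d$ for the same reference. Deactivate the crossing pairs. Put the mark $0$ on a seam, formed by their supports and by the cubes along $\partial\Delta$ which are bad, differ from the reference, or lie where it changes sign. The weight of the result is at least $e^{-C\mathsf d}$ times the product of the two weights, up to a factor $e^{C\ell^{d-2}}$ when the reference is the sign of a half-space.

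\emph{Erasing.} By Lemma~\ref{peierls}, the components which meet a given set $\Sigma$ can be summed at a cost $e^{C|\Sigma|}$, even with an additional factor $e^{\text{size}}$. After pasting, we use this to remove the contours which may not belong to $B$, all of which meet the seam. Components of size larger than $L$ with free position are summed at a cost $2$. We therefore only consider patterns in $\Delta$ whose components all reach $\partial\Delta$.
\smallskip

Including the number of choices of the seam and of its former marks, the total cost of these operations is at most
\be\label{cost}
\exp\big(C\mathsf d\log(2+\ell^{d-1}/\mathsf d)\big).
\ee

Let the cell $\Delta$ have center $x$ and a face with unit normal $n$. We say that $B$, or a pattern, is $\delta$-flat in $\Delta$ if its defect for the reference $\operatorname{sign}((c-x)\cdot n)$ is less than $\delta\ell^{d-1}$. Let $\mathcal Z(\Delta,\delta)$ be the total weight of the $\delta$-flat patterns, and define
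\[
\sigma_A(n)=\lim_{\delta\to0}\ \liminf_{\ell\to\infty}\ \inf_\Delta\ \big(-\ell^{1-d}\log\mathcal Z(\Delta,\delta)\big).
\]
The infimum is over the cells of side $\ell$ with normal within $\delta$ of $n$. A planar wall shows that $\sigma_A(n)<\infty$. A flat pattern has at least $\ell^{d-1}/C$ bad cubes, so $\sigma_A(n)>0$ by Lemma~\ref{peierls}. The same lemma shows that patterns of size larger than $C\ell^{d-1}$ are negligible. Hence $\sigma_A(n)$ is locally Lipschitz in each $\lambda_k\in(0,1]$.

\begin{prop}\label{ldp}
There is $\sigma\in(0,\infty)$ such that $\sigma_A(n)=\sigma|\det A|\,|A^{-T}n|$. For fixed $\delta$ and cells with normal $n$,
\be\label{tile}
\mathcal Z(\Delta,\delta)\ge\exp\big(-(\sigma_A(n)+o(1))\ell^{d-1}\big).
\ee
Under $\mu$, the function $\chi(N\cdot)$ satisfies in $L^1(\T_1)$ the large deviation upper bound with speed $N^{d-1}$ and rate $\sigma\Per$. It satisfies the matching lower bound at smooth sets.
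\end{prop}

\begin{proof}
We work in the coordinates of the lattice. The bound on $\E_\mu e^{\|B\|}$ and the compactness of $BV$ in $L^1$ give exponential tightness, and we may assume that $\|B\|\le MN^{d-1}$.

Let $E$ have finite perimeter. By Vitali's theorem, almost all of its reduced boundary is covered by finitely many disjoint cubes in which $E$ is close to a half-space. If $\chi(N\cdot)$ is close enough to $\one_E$, then averaging over the side shows that each cube contains a concentric cell, of almost the same side, in which $B$ is $\delta$-flat. There are polynomially many choices of these cells. We cut along them and sum the exterior by erasing. This gives the upper bound, with rate $\int_{\partial^*E}\sigma_A(n)$.

Now let $E$ be smooth, and start from the configuration given by the sign of $NE$. Near a point of $\partial E$ with normal $n$, take a cell which almost realizes $\sigma_A(n)$ for a small $\delta$. Its side does not depend on $N$. Place disjoint lattice translates of it along the boundary, so as to cover all but a fraction $C\delta$. Paste arbitrary flat patterns in them and erase the small contours. The macroscopic set is unchanged, and by \eqref{cost} the loss per unit area vanishes with $\delta$. Another application of Vitali's theorem gives the lower bound. The same tiling of a plane gives \eqref{tile}.

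Every $A$ is a limit of matrices $A_N$ with $N\Z^d\subset A_N\Z^d$, and replacing $A$ by $A_N$ changes the weights by $e^{o(\|B\|)}$. By \eqref{conc}, the rate at a smooth set is then determined by the law of $q$, which does not involve the lattice. Apply this to thin discs, and note that $\sigma_A(-n)=\sigma_A(n)$. We find that the surface tension per unit of Euclidean area does not depend on $A$. It is also unchanged when the lattice and the normal are rotated together. So it is a constant $\sigma$.
\end{proof}

We also need to count sheets of the interface which cancel in the $L^1$ limit. From now on $A$ is the identity unless we say otherwise. Let $\mathsf A_\rho(\Lambda)$ be the largest value of $\sum_i\ell_i^{d-1}$ over the families of disjoint cells in $\Lambda$, with sides $\ell_i\in[\sqrt\rho,2\rho]$, in which $B$ is $\delta$-flat. Centers and orientations are taken in a net of mesh $\rho^{-2}$. Let $B''$ consist of the contours of $B$ of size at most $\log^2N$.

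\begin{lem}\label{expo}
If $\xi$ is smooth and $|\xi|\le1$, then
\be\label{ex1}
\log\E_\mu\exp\Big(-\sigma N^{d-1}\int\chi(Nx)\div\xi\,dx+\|B''\|\Big)\le o(N^{d-1}).
\ee
There is $C$ such that, for each $\ep>0$, if $\delta$ is small and $\rho$ is large,
\be\label{ex2}
\log\E_\mu\exp\Big((\sigma-\ep)\mathsf A_\rho(\T_N)-C\|B''\|-\ep\|B\|\Big)\le o(N^{d-1}).
\ee
\end{lem}

\begin{proof}
Given the contours of size larger than $\log^2N$, the mean of $e^{2\|B''\|}$ is $1+o(1)$. Erasing $B''$ changes the first term of the exponent in \eqref{ex1} by $o(\|B''\|)$. So \eqref{ex1} follows from Proposition~\ref{ldp} and Varadhan's lemma.

By cutting and erasing, the probability that $B$ is $\delta$-flat in a given family of cells is at most $C\exp(-(\sigma-\ep/2)\sum\ell_i^{d-1})$. Suppose that $B$ has size $m$ and $k$ components. It then meets at most $C(k+m/\rho)$ boxes of a grid of mesh $\rho$, and there are at most $N^{dk}e^{C(k+m/\rho)}$ choices for these boxes. Every flat cell meets one of them, and it can do so in at most $\rho^C$ ways. For large $\rho$, this last entropy is negligible compared with $\ep\ell_i^{d-1}$. Since $k\le\|B''\|/L+m/\log^2N$, a union bound gives \eqref{ex2}.
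\end{proof}

\subsection{The interface states}\label{s42}
In $\R^d$, we denote by $B$ the configuration left after erasing the finite contours. We consider $\sigma$-finite, $\Z^d$-invariant Gibbs measures $Q$ on fields and marks such that
\be\label{Q}
B\ne\emptyset\quad Q\text{-a.e.}\qquad\text{and}\qquad\varrho:=Q(0\in B)<\infty .
\ee
Then $Q(B\text{ meets }\Lambda_\rho)\le C\varrho\rho^d$. Given $\hat B$, the finite contours form the gas of subsection~\ref{s23}, whose law we still denote by $\mu(\cdot|\hat B)$.

To apply an estimate proved in a box, we condition on the exterior of a large box which $B$ meets. We count as part of $B$ the finite contours which leave the box. By Lemma~\ref{peierls}, the measure of the event that one of them reaches the concentric box of half the side is exponentially small.

\begin{lem}\label{frames}
Given $\phi$, draw independent marks on an isometric image of the lattice, and let $B'$ be their infinite contours. Then, for some $c_1>0$,
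\[
Q\big(0\in B',\ \dist(0,B)>R\big)+Q\big(0\in B,\ \dist(0,B')>R\big)\le C\varrho\,e^{-c_1R}.
\]
\end{lem}

\begin{proof}
The event $\dist(0,B)\in[\rho,2\rho)$ has measure at most $C\varrho\rho^d$. On it, by \eqref{mix}, the field in $\Lambda_{\rho/2}$ is exponentially close to a pure phase. The pure phases do not depend on the lattice, and in them a contour of size $\rho/C$ through the origin is exponentially unlikely. Summing over dyadic $\rho\ge R$ bounds the first term.

For the second, condition on the contours of the new lattice which meet the complement of $\Lambda_R$. If none of them enters $\Lambda_{R/2}$, the same argument applies. Otherwise there is a finite one, of size $m\ge R/C$, which meets $\Lambda_R$. Together with $0\in B$, this has measure at most $\sum_mCR^de^{-\alpha m/2}Q(B\text{ meets }\Lambda_{Cm})$.
\end{proof}

Applied to the original lattice, the lemma shows that the marginal of $\phi$ is $\sigma$-finite. Given $\phi$, the marks therefore have their product law. We call $Q$ an \emph{interface state} if this marginal is invariant under $\R^d$, and we call it ergodic if the marginal is.

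By the ratio ergodic theorem (see the Appendix), invariant functions are limits of ratios of spatial sums, which are insensitive to local changes. So the ergodic components of $Q$, for $\Z^d$ or for $\R^d$, are Gibbs measures and satisfy \eqref{Q}.

The flux of $Q$, and the excess of an observable $Y$, are defined by
\[
\bn_i=Q\big[\chi(e_i)-\chi(0)\big],\qquad
S_Q(Y)=Q\big[\mu(Y|\hat B)-\chi(0)\mu^+(Y)-(1-\chi(0))\mu^-(Y)\big].
\]
By \eqref{mix} and \eqref{tame}, $S_Q$ is a signed measure of mass at most $C\varrho r^d$ on the configurations in $\Lambda_r$, and it extends to observables of polynomial growth. It vanishes on any $Y$ whose conditional mean, given the exterior of some box, is zero. To see this, restrict $Q$ to the event that $B$ meets a much larger box. Finally,
\be\label{shift}
S_Q(Y\circ\tau_{e_i})-S_Q(Y)=\big(\mu^+(Y)-\mu^-(Y)\big)\bn_i .
\ee

\subsection{The structure of the interface states}\label{s43}

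\begin{prop}\label{structure}
Let $Q$ be an ergodic interface state. Then $\bn\ne0$ and, with $n=\bn/|\bn|$,
\begin{gather}
S_Q(\mathsf T(M))=\sigma|\bn|\,(\tr M-n\cdot Mn),\label{KB}\\
\liminf_{\rho\to\infty}|\Lambda_\rho|^{-1}Q[\mathsf A_\rho(\Lambda_\rho)]\ge|\bn|\quad\text{for every }\delta>0.\label{area}
\end{gather}
If $\lambda_k\in(0,1)$ and $\partial\sigma/\partial\lambda_k$ exists, then
\be\label{deriv}
\ep_kS_Q(P_{k,0})=-|\bn|\,\partial\sigma/\partial\lambda_k .
\ee
\end{prop}

\begin{proof}
We first suppose that $Q$ is a Gibbs measure which satisfies \eqref{Q} and is ergodic for $\Z^d$. Let $s(\rho)=\rho^{1-d}|B\cap\Lambda_\rho|$ and $\chi_\rho=\chi(\rho\,\cdot)$. By Lemma~\ref{ratio}, for $g\in L^1(Q)$ and Lipschitz $\psi$ supported in $[-1,1]^d$, we have almost everywhere
\be\label{erg}
\rho^{1-d}\sum_c\psi(c/\rho)\Big(g\circ\tau_c-\frac{Q(g)}\varrho\one_{c\in B}\Big)=o(s(2\rho)).
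\ee
By the ratio ergodic theorem, the size of $B\cap\Lambda_\rho$ and the sum of the $X_c^2$ over this set are $O(|B\cap\Lambda_\rho|)$.
\smallskip

\emph{Step 1: an upper bound on the area.} Replace the pattern of $B$ in $\Lambda_r$ by a constant sign, by cutting, pasting and erasing. The event that this pattern has size $m$ and that the defect is at most $\mathsf d$ has measure at most $e^{-m}C(r+\mathsf d)^d$ times the cost \eqref{cost}. Since $B$ is unbounded, $m\ge r/2$ for large $r$. By the Borel--Cantelli lemma, almost everywhere and for large $r$,
\[
|B\cap\Lambda_r|\le C\mathsf d\log(2+r^{d-1}/\mathsf d).
\]
Let $\delta_\rho$ be the sum of $s(2\rho)/\rho$ and of the distance, in $L^1([-1,1]^d)$, from $\chi_\rho$ to the constants $0$ and $1$. Averaging over $r\in[\rho/2,\rho]$ gives the first of the inequalities
\be\label{two}
s(\rho/2)\le C\delta_\rho\log(2+1/\delta_\rho),\qquad\delta_\rho\le Cs(2\rho)^{d/(d-1)} .
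\ee
The second is the relative isoperimetric inequality. Since $\delta_\rho$ is bounded, so is $s$.
\smallskip

\emph{Step 2: flatness.} Suppose that $\bn=0$. By \eqref{erg}, the measures $D\chi_\rho/s(2\rho)$, which are bounded, tend weakly to zero. By compactness in $BV$, $\delta_\rho=o(s(2\rho))$. With \eqref{two}, this gives $s(\rho/2)=o(s(2\rho))$, which is impossible for a bounded positive function.

So $\bn\ne0$, and \eqref{erg} gives
\[
s(\rho/2)\le C\delta_\rho+o(s(2\rho))\le Cs(2\rho)^{d/(d-1)}+o(s(2\rho)).
\]
If $s$ were small at a large scale, it would decrease geometrically down to a fixed scale. Hence $\liminf s>0$.

Along a subsequence, $\chi_\rho$ converges to an indicator $\one_E$, and $\rho^{1-d}\sum_{c\in B}\delta_{c/\rho}$ converges to a measure $\mathfrak m$ whose support contains the origin. By \eqref{erg}, $D\one_E=\bn\,\mathfrak m/\varrho$. Therefore $E=\{x\cdot n>0\}$, the measure $\mathfrak m$ is $\varrho/|\bn|$ times the area on $\partial E$, and the whole family converges.

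It follows that every cell of side proportional to $\rho$, centered on $\partial E$ at distance $O(\rho)$ and with normal $n$, becomes $\delta$-flat after an arbitrarily small relative change of its side. By stationarity,
\[
Q[\mathsf A_\rho(\Lambda_\rho)]=Q\Big[\one_{0\in B}\sum_{c\in\Lambda_\rho}\frac{\mathsf A_\rho(c+\Lambda_\rho)}{|B\cap(c+\Lambda_\rho)|}\Big].
\]
Covering the plane by such cells and using Fatou's lemma, we obtain \eqref{area}.
\smallskip

\emph{Step 3: differentiation.} Let $t$ be a parameter which changes either $\lambda_k$ into $\lambda_k+t$, or the matrix of the lattice into $1+tM$. Let $\sigma_t$ be the surface tension in the direction $n$, and use a dot for derivatives at $t=0$.

Before the integration over the field, the weight of a pattern is a measure $W_t$ on patterns with their field. By Taylor's formula,
\be\label{taylor}
\log\frac{dW_t}{dW_0}=t\,\Upsilon+O\Big(t^2\Big(\|B|_\Delta\|+\sum_{c\in B\cap\Delta}X_c^2\Big)\Big).
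\ee
Let $Y$ be the derivative of the logarithm of the factors attached to the cube $0$. The weight is a ratio of partition functions, and the logarithmic derivative of each is a sum of conditional means of translates of $Y$. With \eqref{mix}, this gives
\[
\Upsilon=\sum_{c\in\Delta}g\circ\tau_c+\text{boundary terms},\qquad g=\mu(Y|\hat B)-\mu^+(Y).
\]
For the flat cells of Step 2, the boundary terms are at most $C\sqrt\delta\,\ell^{d-1}$. By \eqref{erg}, the sum is $(S_Q(Y)/|\bn|+o(1))\ell^{d-1}$.

Consider the $\delta$-flat patterns for which the error in \eqref{taylor} is at most $Ct^2\ell^{d-1}$ and $\Upsilon\ge(-\dot\sigma+\ep)\ell^{d-1}$. For $t>0$, their total weight is at most
\[
\mathcal Z_t(\Delta,\delta)\exp\big((t\dot\sigma-t\ep+Ct^2)\ell^{d-1}\big).
\]
If $t$ and then $\delta$ are small, this is less than $\exp(-(\sigma+t\ep/2)\ell^{d-1})$ for large $\ell$. Replace these patterns by arbitrary flat ones and use \eqref{tile}. We find that they occur on a set of exponentially small $Q$-measure. The case $\Upsilon\le(-\dot\sigma-\ep)\ell^{d-1}$ is treated with $t<0$. The Borel--Cantelli lemma, for the cells centered at the origin, now gives $S_Q(Y)=-|\bn|\dot\sigma$.

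The observable $Y$ is the local density of $\dot\Psi$, plus derivatives of terms $\log\pi_\iota$. The latter have conditional mean zero given $\phi$, so they do not contribute to $S_Q$. This proves \eqref{deriv}.

For the change of lattice, $\dot\Psi=-\la\mathcal D\phi,\nabla\Psi\ra$ with $\mathcal D=Mx\cdot D+\frac12\tr M$. By subsection~\ref{s33}, $\sum_c\mathsf T(M)\circ\tau_c=-\dot\Psi+\Div R_{Mx}$. The field $R_{Mx}$ is a sum of translates of a local field, whose divergence does not contribute to $S_Q$. By \eqref{shift}, neither does the way in which even terms are assigned to cubes. Proposition~\ref{ldp} gives $\dot\sigma=\sigma(\tr M-n\cdot Mn)$, and \eqref{KB} follows.
\smallskip

\emph{Step 4: conclusion.} By Step 2 and the mixing of the gas, $q(\rho\,\cdot)$ converges weakly to $m_*\operatorname{sign}(x\cdot n)$ along dyadic $\rho$. So $n$ is an $\R^d$-invariant function of $\phi$. All the $\Z^d$-ergodic components of an ergodic interface state therefore have the same $n$, and we may integrate the three relations over them.
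\end{proof}

Let $\bar Q$ be the marginal of $u$ under $Q$, averaged over the orthogonal group and the change of sign.

\begin{prop}\label{generic}
For almost every $\lambda$, the measure $\bar Q/|\bn|$ is the same for all ergodic interface states $Q$.
\end{prop}

\begin{proof}
Since $\sigma$ is locally Lipschitz in each $\lambda_k$, all its partial derivatives exist for almost every $\lambda$. By \eqref{deriv}, the numbers $S_Q(P_{k,0})/|\bn|$ then do not depend on $Q$.

For a function $Y$ of $u$, let $\bar Y$ be its average over the orthogonal group, the change of sign, and the shifts in $[0,1]^d$. The leading term of $P_k$ is $2\int\kappa_k\prod q(x_i)$. By totality, \eqref{shift} and an induction on the degree, $S_Q(\bar Y)/|\bn|$ does not depend on $Q$ when $Y$ is a polynomial in smooth averages of $q$. These polynomials determine finite signed measures, so the same holds for all bounded local $Y$.

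Take for $Y$ the product of a bounded local $G(u)$ and of the conditional probability, given $u$, that the origin lies in a contour of size at least $R$. Let $R\to\infty$. By \eqref{mix} and Lemmas~\ref{peierls} and \ref{frames}, $S_Q(\bar Y)$ converges to $\bar Q[G\,\mathbb P(0\in B|u)]$. Since $\mathbb P(0\in B|u)>0$ almost everywhere, these limits determine $\bar Q$.
\end{proof}

\section{The friction}\label{s5}

Throughout the section, $Q$ is an ergodic interface state. We identify an equivariant vector field with its value at the origin, and we write $(Z,Z')=Q[Z(0)Z'(0)]$ and $\|Z\|_Q^2=(Z,Z)$. Subsection~\ref{s51} is about the invariant vectors of $T_t$. The momentum and the volume are introduced in subsections~\ref{s52} and \ref{s53}, and $\zeta$ is defined in subsection~\ref{s54}.

\subsection{The invariant vectors}\label{s51}

\begin{lem}\label{PF}
The measure $Q$ is reversible, and $T_t$ is a self-adjoint contraction of the equivariant fields in $L^2(Q)$. It preserves the closed fields. The space of fixed points of $T_1$ has dimension at most one.
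\end{lem}

\begin{proof}
Let $\mathsf P_t^\Lambda$ and $T_t^\Lambda$ refer to the dynamics frozen outside a box $\Lambda$. They are symmetric for $Q$. Moreover, $T_t^\Lambda$ is a contraction of $L^2(Q\otimes dx)$ which preserves gradients in $\Lambda$.

The frozen dynamics preserves $\mu^\pm$ and has finite speed. So the first bound of Lemma~\ref{frames} holds, uniformly in $\Lambda$, when $B'$ stands for the infinite contours at time $t$. By symmetry, so does the second. If $G$ is bounded and vanishes unless $B$ is near the origin, the functions $\mathsf P_t^\Lambda G$ are therefore weakly compact in $L^1(Q)$. Testing against local continuous functions identifies their limit as the density of $(GQ)\mathsf P_t$. The same argument applies with the bounded kernel $\mathcal K_t$ inserted.

Thus $\mathsf P_t^\Lambda\to\mathsf P_t$ and $T_t^\Lambda\to T_t$ weakly, and the limits inherit the properties above. To pass to an equivariant field, multiply it by $\one_{\Lambda_\rho}$, divide the squared norms by $|\Lambda_\rho|$, and use the exponential decay of $\mathcal K_t$.

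Since $\mathcal A\ge0$ is positive near the diagonal, $\mathcal K_1-e^{-1}$ has an everywhere positive kernel. If $T_1Z=Z$, then $T_1|Z|\ge|Z|$, with equality because $T_1$ is a contraction. So $Z_+$ and $Z_-$ are fixed. For a nonnegative fixed point, the positivity of the kernel shows that $Z(\phi,\cdot)$ is either zero or positive almost everywhere. By ergodicity, the alternative does not depend on $\phi$. Hence every nonzero fixed point has a strict sign, and no two of them are orthogonal.
\end{proof}

As $t\to\infty$, $T_t$ converges strongly to the orthogonal projection $T_\infty$ on this space.

\subsection{The momentum}\label{s52}
The field $b_i$ is not in $L^2(Q)$, and we need a cutoff. Fix a nonzero $\eta\in C_c^\infty(\R^d)$ with $\eta(0)>0$, and set
\[
g_R(x)=R^{3/2-d}\sum_{c\in B}\eta\Big(\frac{x-c}R\Big)^2,\qquad\theta_R=\theta\cdot J*(1-\sqrt{g_R})_+ .
\]
Here $\theta$ is a smooth cutoff with bounded derivatives, equal to $0$ within distance $5$ of $B$ and to $1$ beyond distance $7$. Then $\theta_R=1$ beyond distance $CR$ from $B$.

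By Step 2 of Proposition~\ref{structure}, $g_R\to\infty$ locally uniformly, so $\theta_R$ eventually vanishes on any bounded set. Also $Q[|D\sqrt{g_R}|^2]\le C\varrho R^{-1/2}$. By dominated convergence,
\be\label{cut}
\mathsf e_R:=Q\Big[\sup_{\Lambda_0}|D\theta_R|^2+e^{-\dist(0,B)}\sup_{\Lambda_0}\theta_R^2\Big]\to0,\qquad\mathsf e_R\le C\varrho .
\ee
Define $F_R(Z)\in\R^d$ by $F_R(Z)_i=Q\big[\int_{\Lambda_0}Z\,Z_{(1-\theta_R)e_i}\,dx\big]$.

\begin{lem}\label{momentum}
On the closed equivariant fields in $L^2(Q)$, $F_R$ converges to a bounded linear map $F$, and $|F(Z)-F_R(Z)|\le C\mathsf e_R^{1/2}\|Z\|_Q$. If moreover $Z\in L^1(Q)$, then $F(Z)_i=(Z,b_i)$.
\end{lem}

\begin{proof}
Apply the second part of Lemma~\ref{far} in $\Lambda_{2\rho}$, to a potential of $Z$ and to $Y=(\theta_R-\theta_{R'})\psi(\cdot/\rho)e_i$, where $\psi$ is smooth and supported in $(-1,1)^d$. Integrate with respect to $Q$, divide by $\rho^d$ and let $\rho\to\infty$. The derivative of $\psi$ does not contribute, since $Y$ is supported near $B$. We obtain
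\[
|F_R(Z)-F_{R'}(Z)|\le C(\mathsf e_R+\mathsf e_{R'})^{1/2}\|Z\|_Q .
\]
The last claim holds because $Z_{(1-\theta_R)e_i}$ is bounded and converges pointwise to $b_i$.
\end{proof}

\subsection{The gradient of the volume}\label{s53}
Let $\chi^\iota$ be the value of $\chi$ after resampling the mark $\iota$. On the torus, for any numbers $\psi_c$,
\be\label{russo}
\nabla\,\E\Big[\sum_c\psi_c\chi(c)\Big|\phi\Big]=\sum_\iota\E\Big[\sum_c\psi_c\big(\chi(c)-\chi^\iota(c)\big)\nabla\log\pi_\iota\Big|\phi\Big].
\ee
The term of $\iota$ vanishes unless $\iota$ is next to $B$ before or after the resampling. The functions $\chi$ and $\chi^\iota$ differ only near $\iota$ and in the hulls of the adjacent small contours. If $t$ is the total size of the latter in the two configurations, they therefore differ on at most $C_k(1+t)^d$ cubes. Finally, a pair changes its value with probability at most $C\ep_k$.

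In $\R^d$, we define $Z^0$ as the right side of \eqref{russo} with $\psi=1$, averaged over the translates of the lattice. By the preceding remarks, Lemma~\ref{peierls} and Lemma~\ref{frames}, all the moments of $Z^0$ on $\{\dist(0,B)\geq R\}$ decay exponentially in $R$.

Let $U_R$ be the conditional mean of $\chi(0)$ given $\phi$, when only the contours of size at most $R$ are erased, averaged over the shifts in $[0,1]^d$. The same remarks show that $\nabla\sum_cU_R\circ\tau_c\to Z^0$, with an error at most $C\rho^de^{-R/C}$ in $L^2$ of the set $\{\dist(0,B)\le\rho\}$. In particular $Z^0$ is closed.

\begin{lem}\label{duality}
We have $F(T_tZ^0)=\bn$ for all $t\in[0,\infty]$. This remains true if $Z^0$ is constructed from a rotated lattice.
\end{lem}

\begin{proof}
By \eqref{skew}, $\la b_i-\partial_i\phi,\nabla U_R\ra$ is a divergence, so $S_Q$ vanishes on it. Because of the average over shifts, $\la\partial_i\phi,\nabla U_R\ra=U'\circ\tau_{e_i}-U'$, where $U'$ has the same means as $U_R$ in the pure phases. By \eqref{shift},
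\[
S_Q(\la b_i,\nabla U_R\ra)=\big(\mu^+(U_R)-\mu^-(U_R)\big)\bn_i\longrightarrow\bn_i .
\]
The observable on the left has mean zero in both phases. By \eqref{mix}, the region $\dist(0,B)>CR$ contributes little to it. So the left side tends to $(Z^0,b_i)$, which proves the claim for $t=0$.

Let $\Omega(x,y)=\nabla_yb_i(x)-\nabla_xb_i(y)=(\partial_{x_i}-\partial_{y_i})\mathcal A(x,y)$. This kernel is bounded, antisymmetric and rapidly decaying. Differentiating the identity $\Div b_i=0$ gives
\[
\mathcal Lb_i(x)=-\Div\Omega(x,\cdot).
\]
Split $\Omega$ into antisymmetric blocks, indexed by pairs of cubes. Each block yields a vector field of bounded support and zero divergence, which is orthogonal to closed fields. By stationarity, $(T_sZ^0,\mathcal Lb_i)=0$. The integrals converge absolutely, because $T_s|\mathcal Lb_i|\le C\sum_ce^{-|c|}(1+X_c)$.

It\^o's formula gives $T_tb_i-b_i=-\int_0^tT_s\mathcal Lb_i\,ds$. Hence $(T_tZ^0,b_i)=\bn_i$ for finite $t$. Since $T_tZ^0$ is closed and integrable, we conclude by Lemma~\ref{momentum}.
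\end{proof}

\subsection{The definition of the friction}\label{s54}
By Lemma~\ref{duality}, $Z^*=T_\infty Z^0$ is not zero. We define $\zeta(Q)\in(0,\infty)$ by the Green--Kubo formula
\be\label{GK}
\frac{|\bn|}{\zeta(Q)}=\|Z^*\|_Q^2=\lim_{t\to\infty}\|T_tZ^0\|_Q^2 .
\ee

\begin{prop}\label{friction}
Let $|\bn|=1$. If $Z\in L^2(Q)$, $T_1Z=Z$ and $v=(Z,Z^0)$, then $Z$ is closed, and
\[
F(Z)=\zeta(Q)\,v\,n,\qquad\|Z\|_Q^2=\zeta(Q)\,v^2 .
\]
For almost every $\lambda$, the number $\zeta(Q)$ does not depend on $Q$.
\end{prop}

\begin{proof}
By Lemma~\ref{PF}, $Z=\zeta(Q)vZ^*$, which gives the first claims.

A fixed point of $T_1$ is determined by its image under $F$. By Lemma~\ref{duality}, we may therefore replace $Z^0$ in \eqref{GK} by its average $\bar Z^0$ over the rotated lattices. The function $(T_t\bar Z^0)(0)^2$ depends only on $u$, and it is invariant under the orthogonal group and the change of sign. Its integral thus depends only on $\bar Q$, and Proposition~\ref{generic} applies.
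\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s6}

We fix any $\lambda$ for which $\zeta(Q)=\zeta$ does not depend on $Q$. We take a local limit in subsection~\ref{s61}, derive its equations in subsection~\ref{s62}, and identify it in subsection~\ref{s63}. Subsequences are extracted without mention. Expectations at the macroscopic time $t$ refer to $\nu_{N^2t}$. By \eqref{ent} and \eqref{size},
\be\label{apriori}
\sup_t\E\|B\|\le CN^{d-1},\qquad\int_0^TI\,dt\le CN^{d-3}.
\ee

\subsection{The local limit}\label{s61}
Define
\[
\bQ_N(G)=N^{1-d}\int_0^T\int_{\T_N}\E\,G(t,x/N,\tau_x\phi)\,dx\,dt ,
\]
where the marks and $B$ are those of the shifted field. A test function is a bounded continuous local function of $(t,x)$, of the configuration and of $B$, which vanishes unless $B$ meets a fixed box.

\begin{lem}\label{limit}
On test functions, $\bQ_N\to\bQ$ and $N\omega(0)\bQ_N\to\bar\omega\,\bQ$, where $\bar\omega\in L^2(\bQ)$. Moreover,
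\[
\bQ=\int\delta_{(t,x)}\otimes Q\ \Pi_t(dx,dQ)\,dt .
\]
The measures $\Pi_t$ have bounded mass and are carried by the ergodic interface states with $|\bn|=1$. Finally, $\bar\omega$ does not depend on the marks, and $T_1\bar\omega=\bar\omega$.
\end{lem}

\begin{proof}
By \eqref{apriori}, $\bQ_N(0\in B)$ and $\bQ_N(|N\omega|^2)$ are bounded. Condition on the marks and on the field outside a fixed box. By the Poincar\'e inequality, the squared Hellinger distance between the conditional law in the box and the Gibbs one has $\bQ_N$-integral $O(N^{-2})$. This gives the tightness of the field and its Gibbs property in the limit. The active pairs are tight by the bound on $\E\|B\|$.

By \eqref{rep2}, the small contours near $B$ have tight sizes, and resampling a mark changes the event that $B$ meets a larger box only on a set of vanishing measure. So the limit is a Gibbs measure, $B$ is the set of its infinite contours, and \eqref{Q} holds. The existence of $\bar\omega$ follows from the $L^2$ bound.

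Next we consider a second configuration, denoted by a prime. It is obtained by shifting the field by some $y\in\R^d$, or by running the dynamics for a unit of time, and then drawing fresh marks. We claim that test functions of the primed configuration can be approximated in $L^2$, uniformly for large $N$, by continuous local functions which vanish unless $B$ is near the origin. It suffices to show that the event $\{0\in B'\}$ is close to
\[
G_{R,R'}=\{\text{the primed contour through $0$ has size at least $R$}\}\cap\{\dist(0,B)\le R'\}
\]
when $1\ll R'\ll R$.

First, $\bQ_N(0\in B',\dist(0,B)>R')\le Ce^{-c_1R'}+o(1)$. The proof is that of Lemma~\ref{frames}, with the dyadic scales stopped at $\log^2N$. On these scales, \eqref{rep1} allows us to replace the law given $\hat B$ by the Gibbs one, with a total error $O(N^{-1/2}\log^CN)$.

It remains to bound $G_{R,R'}\setminus\{0\in B'\}$. For a shift, the bound just proved, with the roles exchanged, shows that $B'$ is near the origin, and then \eqref{rep2} applies. For the dynamics, we compare masses. Because of the average in time, $\bQ_N(0\in B')\to\bQ(0\in B)$. On the other hand, $\bQ$ is invariant under the dynamics, by the proof of Lemma~\ref{PF}. So $\lim_R\limsup_N\bQ_N(G_{R,R'})\le\bQ(0\in B)$. The claim follows.

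For shifts, the claim shows that the marginal of $\phi$ is $\R^d$-invariant and that $\bar\omega$ is a function of $(t,x,\phi)$. For the dynamics, it allows us to pass to the limit in the time average of \eqref{transport}, which gives $T_1\bar\omega=\bar\omega$. The representation of $\bQ$ is its ergodic decomposition, normalized with the help of Proposition~\ref{structure}. The mass of $\Pi_t$ is bounded because $|\bn|\le C\varrho$.
\end{proof}

\subsection{The limiting equations}\label{s62}
We write $n=n(Q)$ and $v=(\bar\omega,Z^0)$. Let $h(t)$ be the limit of $N^{1-d}H(\nu_{N^2t})$. Let $\bar\chi(t,\cdot)$ be the weak limit of $\E\chi(N\cdot)$, averaged over the translates of the lattice.

\begin{prop}\label{weak}
The function $\bar\chi$ is weakly continuous in time. For smooth $\psi$ and $X$, and almost every $t$,
\begin{gather}
-\int\bar\chi\div X\,dx=\int n\cdot X\,d\Pi_t,\qquad\frac d{dt}\int\bar\chi\psi\,dx=-\int v\psi\,d\Pi_t,\label{w1}\\
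\zeta\int v\,n\cdot X\,d\Pi_t=-\sigma\int(\div X-n\cdot DX\,n)\,d\Pi_t .\label{w2}
\end{gather}
For every $t$,
\be\label{w3}
h(t)+\zeta\int_0^t\!\!\int v^2\,d\Pi_s\,ds\le h(0).
\ee
For smooth $\xi(t,x)$ with $|\xi|\le1$, and almost every $t$,
\be\label{w4}
\int(1-n\cdot\xi)\,d\Pi_t\le C\Big(h(t)+\sigma\int\bar\chi\div\xi\,dx\Big).
\ee
\end{prop}

\begin{proof}
The first identity in \eqref{w1} is a summation by parts. For the second, apply \eqref{ent} to the function in \eqref{russo}, with $\psi_c=\psi(c/N)$, averaged over the translates of the lattice. By \eqref{rep2} and the remarks after \eqref{russo}, the second and third powers of its gradient have expected integrals at most $C(N^{d-1}+N^{1/5}I)$. With \eqref{apriori}, this gives the equicontinuity in time. It also allows us to truncate the range of the marks and the sizes of the contours in \eqref{russo}. What remains is a test function, and Lemma~\ref{limit} gives the second identity.

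Inequality \eqref{w3} follows from \eqref{ent}, the weak lower semicontinuity of the $L^2$ norm, and Proposition~\ref{friction}.

To prove \eqref{w2}, let $X$ depend also on $t$, and put $X_N=X(t,\cdot/N)$. By \eqref{ent} and \eqref{stress},
\be\label{balance}
N^{2-d}\int_0^T\E\la\omega,Z_{X_N}\ra\,dt=-N^{2-d}\int_0^T\E\sum_c\Theta_c(X_N)\,dt .
\ee
On the left, split $X_N$ into $(1-\theta_R)X_N$ and $\theta_RX_N$. The first part converges to $\iint X\cdot F_R(\bar\omega)\,d\Pi_t\,dt$. By Lemma~\ref{far} and \eqref{apriori}, the second is asymptotically at most $C(\iint\mathsf e_R\,d\Pi_t\,dt)^{1/2}$, since the derivative of $X_N$ contributes only $CN^{d-2}$ to $\mathsf e(\theta_RX_N)$. We let $R\to\infty$ and use \eqref{cut}, Lemma~\ref{momentum} and Proposition~\ref{friction}. The left side of \eqref{balance} thus tends to $\zeta\iint v\,n\cdot X\,d\Pi_t\,dt$.

On the right, $|\Theta_c(X_N)|\le C/N$. By \eqref{rep1} and \eqref{apriori}, we may replace $\Theta_c$ by $\mu(\Theta_c|\hat B)$, with an error $O(N^{-1/2})$. The sum of the $\Theta_c$ has $\mu$-mean exactly zero, and $\mu(B\ne\emptyset)\le N^{-10d}$. So we may also subtract from each $\Theta_c$ its mean in a pure phase. By \eqref{mix}, the difference is concentrated near $B$. There, $N\Theta_c(X_N)$ is uniformly close to $\mathsf T(DX(c/N))\circ\tau_c$. The right side therefore tends to $-\iint S_Q(\mathsf T(DX))\,d\Pi_t\,dt$, and \eqref{KB} gives \eqref{w2}.

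Finally, let $k(t)$ be the weak limit of $N^{1-d}\E\|B''\|$, and let $e(t)$ be the expression in parentheses on the right of \eqref{w4}. The entropy inequality and \eqref{ex1} give $e\ge k$. Next, $\mathsf A_\rho(\T_N)$ is at least the sum of the $\mathsf A_\rho$ over disjoint translates of $\Lambda_\rho$. The entropy inequality, \eqref{ex2}, \eqref{area} and Fatou's lemma then give $h\ge\sigma\Pi_t(1)-Ck$. By \eqref{w1}, this reads
\[
e\ge\sigma\int(1-n\cdot\xi)\,d\Pi_t-Ck .
\]
The two inequalities together imply \eqref{w4}.
\end{proof}

\subsection{The identification of the limit}\label{s63}
We follow \cite{FHLS,HL}. Let $r(t,x)$ be the signed distance to $\partial E_t$, positive in $E_t$. Set
\[
\xi=\eta(r)Dr,\qquad X=-\tilde\eta(r)\,\partial_tr\,Dr .
\]
The cutoffs are smooth, even and supported where $r$ is smooth. We require that $\eta(0)=1$, that $0\le\eta\le1-r^2$ on the support of $\eta$, and that $\tilde\eta=1$ near this support. Since $\partial_tr$ is constant along the normals, and $\partial_tr+X\cdot Dr=0$ where $\tilde\eta=1$,
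\be\label{calib}
(\xi\cdot D)X=0,\qquad\partial_t\xi+(X\cdot D)\xi+(DX)^T\xi=0 .
\ee
By \eqref{mcf}, $\xi\cdot X+(\sigma/\zeta)\div\xi$ vanishes on $\partial E_t$. Hence, for every unit vector $n$,
\be\label{coer}
|n-\xi|^2+\min(r^2,1)+\Big(n\cdot X+\frac\sigma\zeta\div\xi\Big)^2\le C(1-n\cdot\xi).
\ee

Let $e(t)=h(t)+\sigma\int\bar\chi\div\xi\,dx$. By \eqref{conc} and the entropy inequality, the hypothesis gives $\bar\chi(0)=\one_{E_0}$, and thus $e(0)=0$. Combining \eqref{w1}, \eqref{w2} and \eqref{w3}, we get
\[
e(t)\le\int_0^t\!\!\int\Big[-\zeta v^2+\zeta v\Big(n\cdot X-\frac\sigma\zeta\div\xi\Big)+\sigma\big(\div X-n\cdot DX\,n-n\cdot\partial_t\xi\big)\Big]d\Pi_s\,ds .
\]
The first two terms add up to at most
\[
\frac\zeta4\Big(n\cdot X+\frac\sigma\zeta\div\xi\Big)^2-\sigma(n\cdot X)\div\xi .
\]
The vector field $\xi\div X+(X\cdot D)\xi-X\div\xi-(\xi\cdot D)X$ has zero divergence. By \eqref{w1}, its product with $n$ has zero $\Pi_s$-integral. With \eqref{calib}, this yields
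\[
e(t)\le\int_0^t\!\!\int\Big[\frac\zeta4\Big(n\cdot X+\frac\sigma\zeta\div\xi\Big)^2+\sigma(1-n\cdot\xi)\div X-\sigma(n-\xi)\cdot DX(n-\xi)\Big]d\Pi_s\,ds .
\]
By \eqref{coer} and \eqref{w4}, $e(t)\le C\int_0^te$. So $e\le0$ everywhere, and $\Pi_t$ is carried by $\partial E_t$ for almost every $t$.

It follows from \eqref{w1} that $\bar\chi$ is locally constant in space and time away from the moving boundary. Hence $\bar\chi(t)=\one_{E_t}$ for all $t$. Since $0\le\chi\le1$, the function $\chi(N\cdot)$ converges to $\one_{E_t}$ in $L^1$, in expectation. The first line of \eqref{concl} now follows from \eqref{conc} and the entropy inequality. The second follows from $e(t)\le0$ and \eqref{ex1}. The limits do not depend on the subsequence, and Theorem~\ref{main} is proved.

If $E_t$ shrinks to a point at time $T_*$, then $h=0$ from $T_*$ on. By \eqref{size}, $\Pi_t=0$ for $t>T_*$, and \eqref{w1} gives $\bar\chi(t)=0$. This proves the statement about convex droplets. \qed

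\appendix
\section{}

We prove here the two auxiliary results used above.

\begin{proof}[Proof of Lemma~\ref{peierls}]
In this proof the constants do not depend on $\beta$. The factor of a cube marked $0$ is at most $2\pi_c^0\exp(\beta\int_c|u|)$. Divide the cube into subcubes of side $\ep$. Then
\[
\int_c|u|\le\max_s\int_csu+C\ep\sup_c|Du|,
\]
where $s=\pm1$ is constant on each subcube. We bound the maximum by a sum, which costs a constant $C(\ep)$ per cube, and we extend $s$ by the marks elsewhere.

For fixed $s$, substitute $\phi=\sqrt\beta\,J*s+\varphi$, so that $u=K*s+\beta^{-1/2}J*\varphi$. Let $Y_c=\|J*\varphi\|_{C^1(c)}$. Apart from the active pairs, the contribution of $s$ to $w(\gamma)$ is at most
\[
C^{|\gamma|}\exp\Big(-\frac\beta2\int_\gamma\big(1-(J*s)^2\big)\Big)\ \E_{\mathcal N}\prod_{c\text{ marked }0}\pi_c^0\,e^{C\ep(\beta+\sqrt\beta\,Y_c)} .
\]

Call a cube of $\gamma$ regular if $|J*s|\ge7/8$ on it and on its neighbors. Since $J*s$ is Lipschitz, every other cube of $\gamma$ contributes a fixed positive amount to the integral. This applies in particular to a cube with both signs among its own mark and those of its neighbors.

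On a regular cube, $|K*s|\ge7/8$, and hence $\pi_c^0\le2e^{-\beta}+\one_{Y_c>\sqrt\beta/4}$. The $Y_c$ have Gaussian tails and are independent for cubes which do not touch. By H\"older's inequality, each regular cube marked $0$ gains a factor $e^{-\beta/C}$, while each cube marked $0$ loses at most $Ce^{C\ep\beta}$. We fix $\ep$ so small that the gains dominate.

An active pair has a factor at most $4\ep_k$. Every bad cube is next to a cube of one of the two kinds above, or lies in an active support. The lemma follows for large $\beta$.
\end{proof}

Hochman's ratio ergodic theorem \cite{Ho} states the following. For a free, ergodic, measure preserving action of $\Z^d$ on a $\sigma$-finite space, and for $g,g'\in L^1$ with $\int g'\ne0$, the ratio of the sums of $g\circ\tau_c$ and of $g'\circ\tau_c$ over $c\in\Lambda_\rho$ converges almost everywhere to $\int g/\int g'$.

\begin{lem}\label{ratio}
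If $Q$ is a Gibbs measure which satisfies \eqref{Q} and is ergodic for $\Z^d$, then \eqref{erg} holds.
\end{lem}

\begin{proof}
By ergodicity and the Hahn--Banach theorem, an integrable function with zero integral is within $\ep$ in $L^1$ of a sum $\sum_i(g_i\circ\tau_{e_i}-g_i)$, with $g_i\in L^1$. After a summation by parts, the ratio theorem for $|g_i|$ and $\one_{0\in B}$ shows that this sum contributes $O(s(2\rho)/\rho)$ to \eqref{erg}. By the same theorem, the remainder contributes at most $C\ep s(2\rho)$ for large $\rho$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Aida and I. Shigekawa, Logarithmic Sobolev inequalities and spectral gaps: perturbation theory, J. Funct. Anal. 126 (1994).
\bibitem{AC} S. M. Allen and J. W. Cahn, A microscopic theory for antiphase boundary motion and its application to antiphase domain coarsening, Acta Metall. 27 (1979).
\bibitem{AD} S. Armstrong and P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, arXiv:2203.14926.
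\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, Analysis and Geometry of Markov Diffusion Operators, Springer, 2014.
\bibitem{BIV} T. Bodineau, D. Ioffe and Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, J. Math. Phys. 41 (2000).
\bibitem{CDS} P. Cardaliaguet, N. Dirr and P. E. Souganidis, Scaling limits and stochastic homogenization for some nonlinear parabolic equations, arXiv:2004.03857.
\bibitem{Ch} S. Chatterjee, Stein's method for concentration inequalities, Probab. Theory Related Fields 138 (2007).
\bibitem{DOPT} A. De Masi, E. Orlandi, E. Presutti and L. Triolo, Glauber evolution with Kac potentials I, Nonlinearity 7 (1994).
\bibitem{FFG} R. Fern\'andez, P. A. Ferrari and N. L. Garcia, Loss network representation of Peierls contours, Ann. Probab. 29 (2001).
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T. M. Simon, The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions, arXiv:2003.05478.
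\bibitem{Fu1} T. Funaki, Singular limit for stochastic reaction-diffusion equation and generation of random interfaces, Acta Math. Sin. 15 (1999).
\bibitem{Fu2} T. Funaki, Interface motion from Glauber--Kawasaki dynamics of non-gradient type, arXiv:2404.18364.
\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Comm. Math. Phys. 185 (1997).
\bibitem{GH} M. Gage and R. S. Hamilton, The heat equation shrinking convex plane curves, J. Differential Geom. 23 (1986).
\bibitem{GG} S. Ganguly and R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.
\bibitem{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).
\bibitem{HL} S. Hensel and T. Laux, A new varifold solution concept for mean curvature flow: convergence of the Allen--Cahn equation and weak-strong uniqueness, arXiv:2109.04233.
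\bibitem{Ho} M. Hochman, A ratio ergodic theorem for multiparameter non-singular actions, J. Eur. Math. Soc. 12 (2010).
\bibitem{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, J. Differential Geom. 20 (1984).
\bibitem{Is} R. B. Israel, Convexity in the Theory of Lattice Gases, Princeton University Press, 1979.
\bibitem{KS} M. A. Katsoulakis and P. E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, Comm. Math. Phys. 169 (1995).
\bibitem{KB} J. G. Kirkwood and F. P. Buff, The statistical mechanical theory of surface tension, J. Chem. Phys. 17 (1949).
\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).
\bibitem{KT} C. Kuehn and J. M. T\"olle, A gradient flow formulation for the stochastic Amari neural field model, arXiv:1807.02575.
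\bibitem{LST} H. Lacoin, F. Simenhaus and F. L. Toninelli, Zero-temperature 2D Ising model and anisotropic curve-shortening flow, arXiv:1112.3160.
\bibitem{Li} I. M. Lifshitz, Kinetics of ordering during second-order phase transitions, Sov. Phys. JETP 15 (1962).
\bibitem{SS} E. Sandier and S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg--Landau, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Sp} H. Spohn, Interface motion in models with stochastic dynamics, J. Stat. Phys. 71 (1993).
\bibitem{Va} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. Ser. 283, 1993.
\end{thebibliography}

\end{document}
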